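\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ee}{\mathfrak e}
\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\bV}{\mathbb V}
\newcommand{\bU}{\mathbb U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\dist}{dist}
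\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\erfc}{erfc}

\begin{document}
\title[Inviscid limit with measure vorticity]{The Navier--Stokes equations in $\R^2_+$ with measure initial vorticity: zero-viscosity limit and vortex rebound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes equations in the half-plane with the no-slip condition. The initial vorticity is a finite measure, supported away from the wall, whose singular parts of opposite signs are separated. We justify the Prandtl approximation, pointwise and at the rate $\sqrt{\nu t}$ in $L^1$, on a time interval that depends only on the size of the data and on the separation distance. For finite-energy vortex sheets, the Leray solutions converge along subsequences to weak solutions of the Euler equations. For finitely many point vortices, we prove convergence to Lamb--Oseen vortices at the rate $\nu t$ and determine the correction of order $\sqrt\nu$ to their trajectories. This correction drives a single vortex away from the wall.
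\end{abstract}
\maketitle

\section{Introduction}

\subsection{Presentation of the problem and related results}
We study the limit $\nu\to0$ of
\begin{equation}\label{NS}
\pa_tu+u\cdot\nabla u+\nabla\pi=\nu\Delta u,\qquad \dv u=0,\qquad u|_{y=0}=0,
\end{equation}
where $X=(x,y)\in\R^2_+$. The vorticity $\om=\pa_xu_2-\pa_yu_1$ satisfies
\begin{equation}\label{vort}
\pa_t\om+u\cdot\nabla\om=\nu\Delta\om,
\end{equation}
and, with $k(X)=X^\perp/(2\pi|X|^2)$ and $X^*=(x,-y)$,
\[
u(X)=\BS[\om](X):=\int_{\R^2_+}\big(k(X-X')-k(X-X'^*)\big)\om(X')\,dX'.
\]

In the whole plane, singular vorticities have been studied for a long time. Delort \cite{De} constructed weak Euler solutions for vortex sheets of one sign, and Majda \cite{Maj} obtained such solutions as viscous limits; see also \cite{Sc}. Gallay \cite{Ga} showed that point vortices evolve into Lamb--Oseen vortices, up to an error $O(\nu t)$ in $L^1$. Vortices in an ambient flow are treated in \cite{DoG,Ng}.

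A no-slip wall creates a boundary layer, and the inviscid limit is then equivalent to the vanishing of the dissipation near the wall \cite{Ka}. It is known for short times when the data are analytic \cite{SC,NN}, analytic near the wall \cite{KVW}, or smooth and irrotational near the wall \cite{Mae}. Huang, Wang, Yue and Zhang \cite{HWYZ} reached bounded vorticities supported away from the wall. For vortex sheets there is a conditional criterion of Sueur \cite{Su}.

For measure data and fixed $\nu$, Abe \cite{Abe} solved \eqref{NS} when the atomic part is small compared with $\nu$. A single vortex of arbitrary strength was treated by Dalibard and Gallay \cite{DG} and by Wang, Yue and Zhang \cite{WYZ1}. The work closest to ours is \cite{WYZ2}. For one point vortex and a short time, its main theorem gives an error $O(\nu t)$ in $L^1(y\ge1)$ with respect to a Lamb--Oseen vortex, and an error $O(\sqrt\nu)$ in $L^1_yL^p_x$, $1<p\le\infty$, with respect to a boundary layer corrector. The center of the vortex is located up to $O(\sqrt\nu\,t)$. An extension to several point vortices is indicated there in a remark. The proof relies on a matched expansion, and hence on knowing the structure of the interior flow.

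We show that no such knowledge is needed. Fix $q>2$ and let
\begin{equation}\label{data}
\om_0=\sum_{j=1}^N\alpha_j\mu_j+f_0,
\end{equation}
where $\alpha_j\in\R$, the $\mu_j$ are \emph{arbitrary} probability measures with compact supports $A_j$, and $f_0\in L^q$ has compact support. Let $A=\supp f_0\cup\bigcup_jA_j$, and let $d,M>0$ be such that
\begin{equation}\label{sep}
A\subset\{y\ge d\},\quad \dist(A_i,A_j)\ge d\ \ (i\ne j),\quad \sum_j|\alpha_j|+\|f_0\|_{L^1}+d^{2-2/q}\|f_0\|_{L^q}\le M.
\end{equation}
For instance, every measure with compact support in the open half-plane whose positive and negative parts have disjoint supports is admissible.

Given an outer flow $U(t,x)$, the impulsively started Prandtl problem is
\begin{equation}\label{Pr}
\left\{\begin{aligned}
&\pa_tu^P+u^P\pa_xu^P-\Big(\int_0^z\pa_xu^P\,dz'\Big)\pa_zu^P-\pa_z^2u^P=\pa_tU+U\pa_xU,\\
&u^P|_{z=0}=0,\qquad u^P|_{z=\infty}=U,\qquad u^P|_{t=0}=U(0).
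\end{aligned}\right.
\end{equation}
It is solved in Proposition \ref{prop:fix} below. We put $\om^P=-\pa_zu^P$ and $\om^P_\nu[U]=\nu^{-1/2}\om^P(t,x,y/\sqrt\nu)$. Let $P_y=e^{-y|D_x|}$, with kernel $P(x,y)=y/(\pi(x^2+y^2))$. The slip velocity induced by the interior vorticity is
\[
U^\sharp(t)=\int_0^\infty\zeta(y)P_y\om(t,\cdot,y)\,dy,
\]
where the cut-off $\zeta$, fixed in Section \ref{sec:not}, vanishes for $y\le d/3$ and equals $1$ for $y\ge d/2$.

\begin{theorem}\label{thm1}
There is $c_*=c_*(q)>0$ with the following property. Assume \eqref{data}, \eqref{sep}, $0<\nu\le M$, and let $T=c_*d^2/M$. Then \eqref{NS} has a global solution, smooth and of finite energy for $t>0$, such that $\om(t)\rightharpoonup\om_0$ in the open half-plane as $t\to0$, and for $0<t\le T$
\begin{equation}\label{main1}
\big\|(\om-\om^P_\nu[U^\sharp])(t,\cdot,y)\big\|_{L^p(\R)}\le Ce^{-cy^2/(\nu t)},\qquad 0<y\le d/2,\quad 1\le p\le\infty.
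\end{equation}
Moreover, with $u$ extended by zero, there are solutions $\rho_j\ge0$ and $f$ of the linear equation \eqref{vort} in $\R^2$, with initial data $\mu_j$ and $f_0$, such that
\begin{gather}
\Big\|\om-\om^P_\nu[U^\sharp]-\sum_j\alpha_j\rho_j-f\Big\|_{L^1(\R^2_+)}\le C\sqrt{\nu t},\label{main2}\\
\int_{\dist(X,A_j)\ge d/3}\rho_j\,dX+\int_{\dist(X,A)\ge d/3}|f|\,dX\le Ce^{-c/(\nu t)}.\label{main3}
\end{gather}
The constants $C,c>0$ depend only on $d,M,q$.
\end{theorem}

\begin{corollary}\label{cor}
Assume in addition that $u_0=\BS[\om_0]\in L^2$. Then the above solution is the Leray solution, and $\nu\int_0^T\!\int_{y<d/2}|\om|^2\le C\sqrt\nu$. Every sequence $\nu\to0$ has a subsequence along which $u$ converges weak-$*$ in $L^\infty(0,T;L^2)$ to $\BS[\om^E]$, where $\om^E(t)$ is a measure supported in $\{y\ge d/2\}$ and $\om^E$ solves the Euler equations, in the weak form \eqref{weak}, with data $\om_0$.
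\end{corollary}

For point vortices $\om_0=\sum_j\alpha_j\delta_{z_j}$ with $\alpha_j\neq0$, we can say much more. Let $Z=(Z_1,\dots,Z_N)$ solve the Kirchhoff system
\[
Z_j'=\cK_j(Z):=\sum_{i\ne j}\alpha_ik(Z_j-Z_i)-\sum_i\alpha_ik(Z_j-Z_i^*),\qquad Z_j(0)=z_j,
\]
and let $U^E(t,x)=\sum_j\alpha_jP(x-Z_{j,1}(t),Z_{j,2}(t))$. With $\om^P$ the Prandtl vorticity for $U^E$, define
\begin{equation}\label{Z1}
D(t,x)=\int_0^\infty z\,\om^P\,dz,\qquad (Z^1_j)'=\nabla\cK_j(Z)Z^1-\nabla^\perp(P_yD)(Z_j),\qquad Z^1(0)=0.
\end{equation}
None of these objects depends on $\nu$. Let $G(\eta)=(4\pi)^{-1}e^{-|\eta|^2/4}$.

\begin{theorem}\label{thm2}
Let $\om_0=\sum_j\alpha_j\delta_{z_j}$ and let $T$ be as in Theorem \ref{thm1}. There are $\nu_0,C>0$ and curves $X_j(t)$ such that, for $\nu\le\nu_0$ and $0<t\le T$, the estimates \eqref{main1} and \eqref{main2} hold with $U^E$ in place of $U^\sharp$, and
\begin{gather}
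\Big\|\om(t)-\sum_j\frac{\alpha_j}{\nu t}G\Big(\frac{\cdot-X_j(t)}{\sqrt{\nu t}}\Big)\Big\|_{L^1(y\ge\ell)}\le C_\ell\,\nu t\qquad\text{for every }\ell>0,\label{main4}\\
|X_j(t)-Z_j(t)-\sqrt\nu\,Z_j^1(t)|\le C\nu t^2.\label{main5}
\end{gather}
If $\om_0=\alpha\delta_{(0,y_0)}$, the solution is the unique one of \cite{DG}, and as $t\to0$
\begin{equation}\label{main6}
Z^1(t)=\Big(\frac{\alpha\,t^{3/2}}{3\pi^{3/2}y_0^2}+O(t^{5/2}),\ \ \kappa_*\frac{\alpha^2t^{5/2}}{y_0^4}+O(t^{7/2})\Big),
\end{equation}
where $\kappa_*\ge(40\pi^{5/2})^{-1}$ is a universal constant.
\end{theorem}

\begin{remark}
For one vortex, Theorem \ref{thm2} recovers the main theorem of \cite{WYZ2} and sharpens it. The boundary layer estimate becomes pointwise in $y$, includes $p=1$, and gives $\sqrt{\nu t}$ after integration. The bound $X-Z=O(\sqrt\nu\,t)$ is replaced by an expansion.

By \eqref{main5} and \eqref{main6}, for small fixed $t$ and small $\nu$ the vortex has risen by an amount of order $\sqrt\nu\,t^{5/2}$, whatever the sign of $\alpha$. This is the onset of the rebound observed in simulations \cite{Or} and discussed in \cite{DG}. Also, $|X-Z|$ is then comparable to the core size, so that Lamb--Oseen vortices centered at $Z(t)$ do \emph{not} approximate $\om$ in $L^1$.
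\end{remark}

\begin{remark}
To our knowledge, Corollary \ref{cor} is the first unconditional inviscid limit for general vortex sheets of distinguished sign in the presence of a no-slip wall. Our results are local in time, and we do not claim uniqueness for general infinite-energy data. Some separation of signs is to be expected, since a tight dipole travels arbitrarily fast.
\end{remark}

\subsection{The key ingredients}
As in \cite{Mae,HWYZ,WYZ2}, we distinguish the boundary, a middle region and the interior.

\subsubsection{Strategy in the middle region}
The interior velocity is not bounded uniformly in $\nu$. Nevertheless, the moments of a vorticity of one sign satisfy a recursion of Catalan type. Carried to the order $(\nu t)^{-1}$, it shows that only a mass $e^{-c/(\nu t)}$ reaches the middle region. Moment methods for confinement go back to \cite{ISG}. Cao, Fan and Wang \cite{CFW} recently used the convolution structure of the recursion to bound the support of nonnegative $L^1$ Euler vorticity. Lemma \ref{lem:conf} is a viscous and localized estimate of this kind.

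\subsubsection{Strategy near the boundary}
Once the middle region is almost empty, the wall sees the interior only through a harmonic field controlled by the total variation. We use the vorticity formulation, with analytic and Gaussian weights, in the spirit of \cite{Mae,NN,KVW}. We freeze the analytic weight at frequency $\nu^{-1}$ and measure the vorticity by its tails in $y$. The Navier--Stokes and Prandtl problems are then solved by the same contraction, and compared at the level of their kernels.

\subsubsection{Strategy near the point vortices}
We use the relative entropy with respect to $G$, as Gallay and Wayne \cite{GW} did for the large-time problem. We subtract from it a linear functional built from Gallay's deformation profiles \cite{Ga}. This cancels the external strain and gives the rate $\nu t$.

\subsection{Notations}\label{sec:not}
\begin{enumerate}
\item By scaling we take $d=13$ and $M=1$, so that $\nu\le1$. We always assume $T\le1$.
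\item The smooth cut-offs $\chi,\chi_1,\zeta$ depend only on $y$. We take $\chi=1$ for $y\le1$ and $\chi=0$ for $y\ge2$; $\chi_1=1$ for $y\le2$ and $\chi_1=0$ for $y\ge3$; $\zeta=0$ for $y\le5$ and $\zeta=1$ for $y\ge6$.
\item $O(\ee)$ denotes a quantity bounded by $Ce^{-c/(\nu t)}$. Such a bound absorbs all powers of $(\nu t)^{-1}$. Before Section \ref{sec:pv}, constants depend only on $q$, unless stated otherwise.
\item $g_\tau(y)=(4\pi\tau)^{-1/2}e^{-y^2/(4\tau)}$, $|D|=|D_x|$, and $\jb{n}=(1+|n|^2)^{1/2}$. The Green function is $\Gamma(X,X')=\frac1{2\pi}\log(|X-X'|/|X-X'^*|)$.
\item Fix $\phi\in C_c^\infty(-1,1)$ with $\sum_{n\in\mathbb Z}\phi(\cdot-n)=1$, and let $v_n=\phi(D_x-n)v$. The multiplier bounds of Lemma \ref{lem:mult} are used throughout.
\item We use freely $\|\BS[v]\|_\infty\le C\|v\|_1^{1/2}\|v\|_\infty^{1/2}$ and $\|\BS[v]\|_\infty\le C(\|v\|_1+\|v\|_q)$. We also use Nash's bound $\|\rho(t)\|_\infty\le C(\nu t)^{-1}\|\rho(0)\|_1$ for solutions of \eqref{vort} in $\R^2$ with any divergence-free drift \cite{CL}.
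\end{enumerate}

\section{Viscous profiles in the half plane}

\subsection{Functional spaces}
Let $0<\theta\le1/40$, to be fixed in Section \ref{sec:bd}, and let $0<T_1\le T$. Put
\[
\lambda_n(t)=\exp\Big(\big(1-\tfrac t{2T}\big)\min(|n|,\nu^{-1})\Big),\qquad
[F]_n=\sup_{0<t\le T_1}\sup_{Y\ge0}\lambda_n(t)e^{\frac{\theta Y^2}{\nu t}}\|F_n(t)\|_{L^1(y>Y)}.
\]
For functions $F,w,a$ of $(t,x,y)$ and $U$ of $(t,x)$, define
\begin{gather*}
\|F\|_\bY=\sum_n[F]_n,\qquad \|w\|_\bX=\sum_n\Big(\jb n[w]_n+\big[(y+\sqrt{\nu t})\pa_yw\big]_n\Big),\\
\|a\|_\bV=\sum_n\jb n\sup_{t,y}\lambda_n\|a_n\|_{L^1_x},\qquad
\|U\|_\bU=\sum_n\jb n^3\lambda_n(0)\Big(\|U_n(0)\|_{L^1}+\sup_tt^{1/2}\|\pa_tU_n\|_{L^1}\Big).
\end{gather*}
The spaces $\bX^+,\bY^+,\bV^+,\bU^+$ are defined in the same way, with $2\theta$ in place of $\theta$ and $\lambda_n^+=\exp((\frac32-\frac t{2T})|n|)$ in place of $\lambda_n$. Note that $\lambda_n\le e^{-|n|/2}\lambda_n^+$.

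The stream function of $\BS[w]$ is $\psi=-\frac12\int_0^\infty\int_{|y-z|}^{y+z}P_rw(z)\,dr\,dz$. Hence the first component of $\BS[w]$ is
\[
\cU w(y)=\frac12\int_0^\infty\big(P_{y+z}-\operatorname{sgn}(y-z)P_{|y-z|}\big)w(z)\,dz,
\]
and the no-slip condition reads $\int_0^\infty P_y\om\,dy=0$. The Prandtl analogue of $\cU$ is $\cU^0w(y)=\int_y^\infty w\,dz$.

Write $w_n=-\int_y^\infty\pa_yw_n$, and note that $|\psi|+|\pa_x\psi|\le\int z\|w(z)\|_{W^{1,\infty}_x}dz$. We obtain, if $\|w\|_\bX\le1$,
\begin{equation}\label{pt}
\|w(t,\cdot,y)\|_{L^1\cap L^\infty}\le\frac{C}{\sqrt{\nu t}}e^{-\frac{\theta y^2}{\nu t}},\qquad \|\BS[w]\|_\infty\le C,\qquad \|\BS[w]\|_2^2=-\int\psi w\le C\sqrt{\nu t}.
\end{equation}

\subsection{The boundary layer equations}
The operator-valued kernel
\[
\mathcal N(\tau,y,z)=e^{\tau\pa_x^2}\Big[g_\tau(y-z)+g_\tau(y+z)+2|D|\int_0^\infty g_\tau(y+z+r)e^{r|D|}dr\Big]
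\]
is the heat kernel of $\R^2_+$ with the condition $(\pa_y+|D|)\mathcal N|_{y=0}=0$. This condition conserves $\int P_y\,\cdot\,dy$, so $\int P_y\mathcal N\,dy=P_z$. Put $H(\tau,y)=\mathcal N(\tau,y,0)$ and $S=\mathcal N-HP_z$, that is,
\begin{equation}\label{S}
S(\tau,y,z)=e^{\tau\pa_x^2}\Big[g_\tau(y-z)+g_\tau(y+z)-2g_\tau(y)P_z-2|D|\int_0^zg_\tau(y+r)P_{z-r}\,dr\Big].
\end{equation}
Then $\int P_yH\,dy=1$ and $\int P_yS\,dy=0$. The operator $S(\tau)$ with kernel \eqref{S} is the Stokes semigroup written for the vorticity \cite{Abe,DG}. Define
\[
\cS F(t)=\int_0^tS(\nu(t-s))F(s)\,ds,\qquad \cT U(t)=H(\nu t)U(0)+\int_0^tH(\nu(t-s))\pa_sU(s)\,ds.
\]
Define $\cS^0,\cT^0$ likewise from $S^0=g_\tau(y-z)+g_\tau(y+z)-2g_\tau(y)$ and $H^0=2g_\tau(y)$. Finally, let
\[
B(a,w)=a\,\pa_xw-\Big(\int_0^y\pa_xa\,dy'\Big)\pa_yw,
\]
which is the transport of $w$ by the divergence-free field, tangent to the wall, with first component $a$. We consider
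\begin{align}
w&=-\cT U+\cS\big(J-B(a+\cU w,w)\big),\label{eqw}\\
p&=-\cT^0U-\cS^0B(U+\cU^0p,p).\label{eqp}
\end{align}
A solution of \eqref{eqw} satisfies
\begin{equation}\label{pde}
\pa_tw-\nu\Delta w+B(a+\cU w,w)=J\quad\text{in }\R^2_+,\qquad \int_0^\infty P_yw\,dy=-U.
\end{equation}
A solution of \eqref{eqp} satisfies $\pa_tp-\nu\pa_y^2p+B(U+\cU^0p,p)=0$ and $\int p\,dy=-U$. Integrating from $y=\infty$, we see that $U+\cU^0p$ solves \eqref{Pr} in the variable $z=y/\sqrt\nu$. Both \eqref{eqp} and the norm of $\bX^+$ are independent of $\nu$ in that variable.

\begin{proposition}\label{prop:fix}
Given $C_0$ and $\theta$, there are $C,T_0>0$, independent of $\nu$, such that the following holds for $T\le T_0$.

(1) If $\|a\|_\bV+\|U\|_\bU+\|J\|_\bY\le C_0$, then \eqref{eqw} has a solution with $\|w\|_\bX\le C$.

(2) If $\|U\|_{\bU^+}\le C_0$, then \eqref{eqp} has a unique solution with $\|p\|_{\bX^+}\le C$. The map $U\mapsto p=:\om_\nu^P[U]$ is Lipschitz from this ball of $\bU^+$ to $\bX^+$, uniformly in $\nu$ and $T_1$.
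\end{proposition}

This is proved in Section \ref{sec:semi}.

\subsection{The deformation of a vortex}
In polar coordinates $(r,\vartheta)$ for $\eta\in\R^2$, let
\[
\cA h=\Theta\,\pa_\vartheta h+\tfrac12\Delta^{-1}(G\pa_\vartheta h),\qquad \Theta(r)=\frac{1-e^{-r^2/4}}{2\pi r^2}.
\]
Thus $G\cA h=\Lambda(Gh)$, where $\Lambda v=(k*G)\cdot\nabla v+(k*v)\cdot\nabla G$. Since $\pa_\vartheta$ commutes with $G$, $\Theta$ and $\Delta^{-1}$, we have $\int Gh\,\cA h=0$.

\begin{lemma}\label{lem:A}
Let $Q$ be a homogeneous harmonic polynomial of degree $l\ge2$. There is a smooth $h$ in the $l$-th angular mode, depending linearly on $Q$, with $\cA h=Q$ and $|\nabla^mh|\le C_{m,Q}\jb\eta^{l+2-m}$ for all $m$.
\end{lemma}

\begin{proof}
We use the following result of \cite{Ga}, recalled in \cite[Section 2.1]{WYZ2}. On each angular mode $l\ge2$, the operator $\Lambda$ is a bijection of the space of functions $Gh$, where $h$ is smooth and all its derivatives grow at most polynomially. This gives $h$. The Schwartz function $G\pa_\vartheta h$ has vanishing moments of orders $0$ and $1$, so $|\nabla^m\Delta^{-1}(G\pa_\vartheta h)|\le C\jb\eta^{-2-m}$. The bounds follow from $\pa_\vartheta h=\Theta^{-1}(Q-\frac12\Delta^{-1}(G\pa_\vartheta h))$ and $h=-l^{-2}\pa_\vartheta^2h$.
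\end{proof}

\section{Proof of zero-viscosity limit}

\subsection{Decomposition of the vorticity}
We first mollify $\mu_j$ and $f_0$ with a radial kernel. The new data are smooth and satisfy \eqref{sep} with distances at least $12$. We keep the notation $A_j,A$ for their supports.

Let $u$ be the Leray solution. It is smooth for $t>0$, it belongs to $C([0,\infty);L^2)$, and $t^{1/2}(\|u\|_\infty+\|\nabla u\|_2)$ is continuous and vanishes at $t=0$. Extend $u$ by zero to $y<0$; the extension is divergence free, and Lipschitz for $t>0$. Let $\rho_j,f$ solve \eqref{vort} in $\R^2$ with data $\mu_j,f_0$. They are continuous in time with values in $L^1\cap L^4$, each $\rho_j$ is a probability density, and $\|f\|_1,\|f\|_q\le1$. In $\R^2_+$ we set
\[
\om_I=\sum_j\alpha_j\rho_j+f,\qquad b=\om-\om_I,\qquad w=\chi\om.
\]
The function $b$ also solves \eqref{vort}. The function $w$ solves \eqref{pde} with
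\begin{equation}\label{aUJ}
a=\chi_1\,\cU\big((1-\chi)\om\big),\qquad U=a|_{y=0},\qquad J=(u_2\chi'-\nu\chi'')\om-2\nu\chi'\pa_y\om.
\end{equation}
Our control quantity is
\[
E(t)=t^{1/2}\|\BS[b]\|_\infty+t^{1/2}\max_j\|\BS[\rho_j]\|_{L^\infty(\dist(\cdot,A_j)\ge2)}+\|b\|_{L^1(y\ge1/4)}.
\]

We claim that $E$ is continuous and $E(0^+)=0$. For the first two terms, use $\BS[b]=u-\BS[\om_I]$ and the facts above. For the third, use Duhamel's formula
\begin{equation}\label{duh}
\om(t)=S(\nu t)\om_0-\int_0^tS(\nu(t-s))\dv(u\om)(s)\,ds.
\end{equation}
By \cite[Proposition 1.1]{DG}, the maps $\tau\mapsto S(\tau)v$ and $\tau\mapsto S(\tau)\nabla v$ are continuous in $L^1$ for $\tau>0$, and $\|S(\tau)\nabla v\|_1\le C\tau^{-1/2}\|v\|_1$. Since $\|u\om\|_1=o(t^{-1/2})$, we get $\om\in C((0,\infty);L^1)$ and $\om-S(\nu t)\om_0\to0$ in $L^1$. Finally, $S(\nu t)\om_0\to\om_0$ in $L^1(y\ge1/4)$ by \eqref{S}.

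\subsection{The main estimates}
In the next three propositions, $T$ is small, depending only on $q$, and we assume that $E\le1$ on $(0,T_1]$ for some $T_1\le T$. All norms refer to this interval.

\begin{proposition}\label{prop:mid}
There is an absolute constant $c_1>0$ such that, for every $m$,
\begin{gather}
\int_{\dist(X,A_j)>1}\rho_j+\int_{\dist(X,A)>3}|f|+\|b\|_{L^1\cap L^\infty(y\ge1)}\le Ce^{-c_1/(\nu t)},\label{mid1}\\
\|(\om,\pa_t\om,J)\|_{W^{m,1}(1\le y\le7)}\le C_me^{-c_1/(\nu t)}.\label{mid2}
\end{gather}
Moreover, for $\varphi\in C_b^2$ supported in $\{y\ge5\}$,
\begin{equation}\label{mid3}
\Big|\frac d{dt}\int\varphi\,\om\Big|\le Ct^{-1/2}\|\varphi\|_{C^2}.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:bd}
The function $w$ satisfies \eqref{eqw}, and $\|w\|_\bX+\|U^\sharp\|_{\bU^+}\le C$.
\end{proposition}

\begin{proposition}\label{prop:comp}
We have $\|w-\om^P_\nu[U^\sharp]\|_\bX\le C\sqrt{\nu T_1}$.
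\end{proposition}

The first is proved in Section \ref{sec:mid}, and the other two in Section \ref{sec:bd}.

\subsection{Proof of Theorem \ref{thm1}}
We have $b=w-\chi\om_I+(1-\chi)b$. By \eqref{mid1} and Nash's bound, the last two terms are $O(\ee)$ in $L^1$ and $O((\nu t)^{-1})$ in $L^\infty$. Thus
\begin{equation}\label{bw}
\|b-w\|_1+\|\BS[b]-\BS[w]\|_\infty=O(\ee).
\end{equation}
In the same way, the part of $\rho_j$ outside the $1$-neighborhood of $A_j$ induces a velocity $O(\ee)$. The remaining part induces a bounded velocity at distance at least $2$ from $A_j$. With \eqref{pt}, this gives $E\le CT^{1/2}$ on $(0,T_1]$. For small $T$ the right side is at most $\frac12$, so by continuity we may take $T_1=T$. In particular
\begin{equation}\label{crude}
\|\om\|_1\le C,\qquad \|\om\|_\infty\le C(\nu t)^{-1},\qquad \|u\|_\infty\le C(\nu t)^{-1/2}.
\end{equation}

Now fix $\nu$ and remove the mollification. The last bound in \eqref{crude} is integrable in time. Hence $\rho_j$ and $f$ are equicontinuous on $[0,T]$ as distributions, and
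\begin{equation}\label{mom}
\int\jb X^m\big(\rho_j+|f|+|(1-\chi)b|\big)dX\le C_{m,A}\,\nu^{-m/2}.
\end{equation}
Here $(1-\chi)b$ solves \eqref{vort} with a source that is $O(\ee)$ and supported in $\{1\le y\le2\}$; for this term we only use, and only claim, the moments in $y$. Since $|\Gamma|\le C(1+\log_+y+\log_+|X-X'|^{-1})$, the energy $-\iint\Gamma\om\om$ is bounded at each $t>0$, uniformly in the mollification.

By the smoothing of Leray solutions, a subsequence converges in $C^\infty_{loc}((0,\infty)\times\overline{\R^2_+})$ to a global solution with finite energy for $t>0$. Along a further subsequence $\rho_j$ and $f$ converge, and their limits take the data $\mu_j$ and $f_0$. The bounds on $E$ and $\|w\|_\bX$, as well as \eqref{mid1}, \eqref{mid2} and \eqref{bw}--\eqref{mom}, pass to the limit by Fatou's lemma. The proofs of \eqref{mid3} and of Propositions \ref{prop:bd} and \ref{prop:comp} then apply to the limit itself.

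Use Proposition \ref{prop:comp} with $T_1=t$. By \eqref{pt} it gives \eqref{main1} for $y\le1$. For $1\le y\le d/2$, both $\om$ and $\om^P_\nu$ are $O(\ee)$, by \eqref{mid2} and \eqref{pt}. Estimate \eqref{main2} follows from Proposition \ref{prop:comp} and \eqref{bw}, and \eqref{main3} from \eqref{mid1}. Finally, $b(t)\to0$ in $L^1(y\ge\ell)$ for each $\ell>0$, so that $\om(t)\rightharpoonup\om_0$. \qed

\subsection{Proof of Corollary \ref{cor}}
We follow \cite{De,Sc}. For $\varphi\in C_c^\infty([0,T)\times\R^2_+)$, let $H_\varphi$ be the symmetrization in $(X,X')$ of $(k(X-X')-k(X-X'^*))\cdot\nabla\varphi(X)$. It is bounded, and continuous off the diagonal. The weak form of the Euler equations is
\begin{equation}\label{weak}
\int\varphi(0)\,d\om_0+\int_0^T\Big(\int\pa_t\varphi\,d\om^E+\iint H_\varphi\,d\om^Ed\om^E\Big)dt=0.
\end{equation}

The mollified velocities converge to $u_0$ in $L^2$. So $u$ is the Leray solution and $\|u(t)\|_2\le\|u_0\|_2$. The dissipation bound follows from \eqref{pt} and \eqref{mid2}.

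On $\supp\varphi$ we have $b=O(\ee)$. We also have $|\BS[b]|\le C_\varphi\sqrt{\nu t}$ there, by \eqref{pt} and \eqref{bw}, because the Biot--Savart kernel vanishes at $y'=0$. Hence $\om_I$ satisfies \eqref{weak} up to an error $o(1)$, and it is equicontinuous in time as a distribution. By \eqref{mid1}, along a subsequence $\om_I(t)$ converges narrowly for every $t$, to a measure $\om^E(t)$ supported within distance $3$ of $A$. It follows that $u\rightharpoonup\BS[\om^E]$.

It remains to exclude concentration. Let $0\le\varphi_r\le1$ equal $1$ on a ball of radius $r$, vanish outside the concentric ball of radius $\sqrt r$, and satisfy $\|\nabla\varphi_r\|_2\le C|\log r|^{-1/2}$. For small $r$, its support meets the $1$-neighborhood of at most one $A_j$. For that $j$,
\[
|\alpha_j|\int\varphi_r\rho_j\le\Big|\int\varphi_r\om\Big|+\int\varphi_r|f|+O(\ee)\le C\|u_0\|_2|\log r|^{-1/2}+Cr^{1-1/q}+O(\ee).
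\]
So the contribution of $\{|X-X'|<r\}$ to $\iint H_\varphi\om_I\om_I$ tends to zero as $\nu\to0$ and then $r\to0$. This proves \eqref{weak}. \qed

\section{Estimates in the middle region}\label{sec:mid}

\subsection{Confinement by moments}
\begin{lemma}\label{lem:conf}
Let $L,C_0\ge1$, and let $0\le\varphi\le1$ satisfy $|\nabla\varphi|+|\nabla^2\varphi|\le L$. Let $u$ be divergence free, and bounded away from $t=0$. Let $0\le\rho\in C((0,T_1];L^1)$ satisfy $\pa_t\rho+u\cdot\nabla\rho\le\nu\Delta\rho$ near $\supp\varphi$, with $\int\varphi\rho\to0$ as $t\to0$. Assume that
\[
u=\beta\,k*\rho+v,\qquad |v|\le C_0t^{-1/2}\qquad\text{on }\supp\nabla\varphi,
\]
where either $|\beta|\le1$ and $\int\rho\le1$, or $\beta=0$ and $\int_{\supp\nabla\varphi}\rho\le1$. If $T_1\le T(L,C_0)$, then
\[
\int_{\varphi=1}\rho(t)\le2\exp\Big(-\frac{\log2}{288L^2\nu t}\Big).
\]
\end{lemma}

\begin{proof}
Let $m_0=1$ and $m_n=\int\varphi^n\rho$ for $n\ge1$. Since $k$ is odd,
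\[
\int\rho\,(k*\rho)\cdot\nabla\varphi^n=\frac12\iint k(X-X')\cdot\big(\nabla\varphi^n(X)-\nabla\varphi^n(X')\big)\rho(X)\rho(X').
\]
Factoring $\varphi(X)^{n-1}-\varphi(X')^{n-1}$, we find
\[
\frac{|\nabla\varphi^n(X)-\nabla\varphi^n(X')|}{|X-X'|}\le nL^2\sum_{i+l=n-2}\varphi(X)^i\varphi(X')^l+nL\varphi(X')^{n-1}.
\]
Therefore, with $C=C(L,C_0)$,
\begin{equation}\label{rec}
m_n'\le\nu L^2n(n-1)m_{n-2}+Cn\,t^{-1/2}m_{n-1}+Cn\sum_{i+l=n-2}m_im_l,\qquad m_n(0)=0.
\end{equation}
Fix $n_0\ge1$ and put $R=R_0+36\nu L^2n_0$. We claim that
\[
m_n(t)\le\frac{(Rt)^{n/2}}{(n+1)^2},\qquad 0\le n\le n_0.
\]
This is true for $n=0$. Assume it below $n$, and integrate \eqref{rec}, using $\sum_{i+l=n-2}(i+1)^{-2}(l+1)^{-2}\le Cn^{-2}$. We obtain
\[
m_n(t)\le\frac{(Rt)^{n/2}}{(n+1)^2}\Big(\frac{18\nu L^2n}R+\frac C{\sqrt R}+\frac CR\Big).
\]
The bracket is at most $1$ if $R_0=R_0(L,C_0)$ is large, and the claim follows. Given $t\le\min\{(8R_0)^{-1},(288L^2)^{-1}\}$, choose $n_0=\lfloor(288L^2\nu t)^{-1}\rfloor$. Then $Rt\le\frac14$ and $m_{n_0}(t)\le2^{-n_0}$.
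\end{proof}

\subsection{Proof of Proposition \ref{prop:mid}}
Since $E\le1$ and $\|\BS[f]\|_\infty\le C$, we have $|u|\le Ct^{-1/2}$ at distance at least $2$ from $\bigcup_jA_j$. We also have $|u-\alpha_jk*\rho_j|\le Ct^{-1/2}$ within distance $1$ of $A_j$, because the image terms are bounded there. We apply Lemma \ref{lem:conf} three times, with an absolute constant $L$:
\begin{itemize}
\item to $\rho_j$, with $\beta=\alpha_j$, $\varphi=0$ on $A_j$, and $\varphi=1$ at distance at least $1$ from $A_j$;
\item to $|f|$, with $\beta=0$, $\varphi=0$ within distance $2$ of $A$, and $\varphi=1$ at distance at least $3$ from $A$;
\item to $|b|$, with $\beta=0$, $\varphi=0$ for $y\le\frac14$, and $\varphi=1$ for $y\ge\frac12$.
\end{itemize}
The functions $|f|$ and $|b|$ are subsolutions by Kato's inequality. This gives the $L^1$ bounds in \eqref{mid1}, and shows that $\om$ and $b$ are $O(\ee)$ in $L^1(\frac12\le y\le8)$.

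Let $X\in\{1\le y\le7\}$ and $r=\nu\sqrt t/2$. Rescale $B(X,r)\times(t-r^2/\nu,t)$ to the unit cylinder $\mathcal Q$. The viscosity becomes $1$. The velocity $\tilde u=ru/\nu$ is bounded, and its curl $\tilde\om=r^2\om/\nu$ satisfies $\|\tilde\om\|_{L^1(\mathcal Q)}\le C\nu^{-1}e^{-c/(\nu t)}\le C$.

Interior estimates for the heat equation with bounded drift bound $\tilde\om$ in $L^\infty_tC^{1,1/2}$ on a smaller cylinder. The elliptic system for $\tilde u$ then bounds $\tilde u$ in $L^\infty_tC^{2,1/2}$. Differentiating the equation and iterating, we bound all space derivatives of $\tilde u$. The same linear estimates then give, for $v\in\{\om,b\}$,
\[
|\nabla^mu(t,X)|\le C_m\nu r^{-m-1},\qquad |\nabla^mv(t,X)|\le C_mr^{-m}\,\frac\nu{r^4}\int_{t-r^2/\nu}^t\int_{B(X,r)}|v|.
\]
Take the supremum or the integral in $X$, and note that $r\ge\nu t/2$. All space derivatives of $\om$ and $b$ are then $O(\ee)$ in $L^1\cap L^\infty(1\le y\le7)$, with an exponent independent of $m$. The equation gives the same for $\pa_t\om$, and \eqref{mid2} follows.

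The function $(1-\chi)b$ solves \eqref{vort} in $\R^2$, with zero data and a source that is $O(\ee)$ in $L^1\cap L^\infty$. The maximum principle completes the proof of \eqref{mid1}.

For \eqref{mid3}, write
\[
\frac d{dt}\int\varphi\om=\nu\int\Delta\varphi\,\om+\int\nabla\varphi\cdot\big(\BS[\om_I]\om_I+\BS[b]\om+\BS[\om_I]b\big).
\]
We have $\|\om\|_{L^1(y\ge1)}\le C$. The term quadratic in $\om_I$ is at most $C\|\varphi\|_{C^2}\|\om_I\|_1^2$, by symmetrization. The next term is controlled by $E\le1$. The last one is $O(\ee)\|\varphi\|_{C^1}$, because $\|\BS[\om_I]\|_\infty\le C(\nu t)^{-1/2}$. \qed

\section{Estimates near the boundary}\label{sec:bd}

From now on $\theta=\min(\frac1{40},\frac{c_1}{16})$ and $T\le c_1/4$.

\subsection{Semigroup estimates}\label{sec:semi}
\begin{lemma}\label{lem:semi}
Uniformly in $\nu\le1$ and $T_1\le T\le1$,
\begin{gather}
\|\cU w\|_\bV\le C\|w\|_\bX,\qquad \|B(a,w)\|_\bY\le C\|a\|_\bV\|w\|_\bX,\label{l1}\\
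\|\cS F\|_\bX\le C\sqrt T\|F\|_\bY,\qquad \|\cT U\|_\bX\le C\|U\|_\bU.\label{l2}
\end{gather}
The same bounds hold for $\cU^0,B,\cS^0,\cT^0$ in the spaces with superscript $+$. Moreover,
\begin{equation}\label{l3}
\begin{gathered}
\|(\cS-\cS^0)F\|_\bX\le C\sqrt{\nu T_1}\|F\|_{\bY^+},\qquad \|(\cT-\cT^0)U\|_\bX\le C\sqrt{\nu T_1}\|U\|_\bU,\\
\|\cS^0F\|_\bX\le CT_1\|F\|_{\bY^+}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
\underline{Products.} The bound for $\cU$ holds because $P_r$ is a contraction on $L^1(\R)$. Write
\[
B(a,w)=a\,\pa_xw-\Big(\frac1y\int_0^y\pa_xa\Big)y\pa_yw.
\]
The piece $B(a_i,w_l)_n$ vanishes unless $|n-i-l|\le3$, and in that case $\lambda_n\le C\lambda_i\lambda_l$. Estimate the factor containing $a_i$ in $L^\infty$ by Bernstein's inequality, and sum. This gives \eqref{l1}.

\underline{The operator $\cS$.} Let $\gamma_\tau(y)=\tau^{-1/2}e^{-y^2/(5\tau)}$. For $i=0,1$ and $y\ge0$, we have $\int_0^\infty|g^{(i)}_\tau(y+r)|dr\le C\tau^{(1-i)/2}\gamma_\tau(y)$. So \eqref{S} and Lemma \ref{lem:mult} give, for $\tau\le1$,
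\begin{equation}\label{ker}
\|\pa_y^iS(\tau)F_n(\cdot,y)\|_{L^1_x}\le C\tau^{-i/2}e^{-c\tau n^2}\int_0^\infty\big(\gamma_\tau(y-z)+\gamma_\tau(y)\big)\|F_n(\cdot,z)\|_{L^1_x}dz.
\end{equation}
Take $\tau=\nu(t-s)$ and $F=F(s)$. The integral over $y>Y$ of the last integral in \eqref{ker} is at most
\[
\frac{2[F]_n}{\lambda_n(s)}\int_\R\gamma_\tau(r)\exp\Big(-\frac{\theta(Y-r)_+^2}{\nu s}\Big)dr\le\frac{C[F]_n}{\lambda_n(s)}\exp\Big(-\frac{2\theta Y^2}{\nu(t+s)}\Big).
\]
Here we used $2\theta\le\frac1{10}$ and $\frac{2r^2}\tau+\frac{(Y-r)_+^2}{\nu s}\ge\frac{Y^2}{\nu s+\tau/2}$. Let $\sigma=Y/\sqrt{\nu t}$, and note that $\frac2{t+s}\ge\frac1t+\frac{t-s}{2t^2}$. With $\bar n=\min(|n|,\nu^{-1})$, we obtain
\[
\jb n[\cS F]_n\le C[F]_n\int_0^T\jb n\,e^{-(\frac{\bar n}{2T}+c\nu n^2)s}ds\le C\sqrt T[F]_n.
\]
Indeed, the integral is $O(T)$ for $|n|\le\nu^{-1}$, and otherwise $\frac1{2T\nu}+c\nu n^2\ge c|n|/\sqrt T$.

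For the derivative, use $\int_Y^\infty y\,v\,dy=Y\int_Y^\infty v+\int_Y^\infty\int_{Y'}^\infty v\,dy\,dY'$. It shows that the weight $y+\sqrt{\nu t}$ costs a factor $C\sqrt{\nu t}(1+\sigma)$. Hence
\[
\big[(y+\sqrt{\nu t})\pa_y\cS F\big]_n\le C[F]_n\sup_{t,\sigma}\int_0^t(1+\sigma)\sqrt{\frac t{t-s}}\,e^{-\theta\sigma^2\frac{t-s}{2t}}ds\le CT_1[F]_n.
\]
The kernel $S^0$ satisfies \eqref{ker} without the factor $e^{-c\tau n^2}$. This factor is not needed for the weight $\lambda^+_n$, and the argument allows the exponent $2\theta\le\frac1{20}$. Since $\jb n\lambda_n\le C\lambda_n^+$, we also get the last bound in \eqref{l3}.

Next,
\[
S-S^0=(e^{\tau\pa_x^2}-1)S^0+2e^{\tau\pa_x^2}\Big[g_\tau(y)(1-P_z)-|D|\int_0^zg_\tau(y+r)P_{z-r}dr\Big].
\]
This kernel satisfies \eqref{ker} with $e^{-c\tau n^2}$ replaced by $\jb n^2(\tau+z)$ inside the integral. Multiplication by $\tau+z$ turns a tail with exponent $2\theta$ into one with exponent $\theta$, and gains $C\sqrt{\nu T_1}$. As $\jb n^3\lambda_n\le C\lambda_n^+$, the first bound in \eqref{l3} follows.

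\underline{The operator $\cT$.} Write $H=e^{\tau\pa_x^2}H^0+H_1$. Differentiating the definition of $H_1$ in $\tau$ and in $y$, and integrating by parts in $r$, gives
\[
H_1=2\int_0^\tau e^{\tau'\pa_x^2}\big(|D|^2g_{\tau'}-|D|g'_{\tau'}\big)d\tau',\qquad \pa_yH_1=-|D|H.
\]
Thus, for $i=0,1$,
\begin{align*}
\|\pa_y^iH^0(\tau)U_n\|_{L^1(y>Y)}&\le C\tau^{-i/2}e^{-Y^2/(6\tau)}\|U_n\|_1,\\
\|\pa_y^i(H-H^0)(\tau)U_n\|_{L^1(y>Y)}&\le C\jb n^{2+i}\tau^{(1-i)/2}e^{-Y^2/(6\tau)}\|U_n\|_1.
\end{align*}
The bounds for $\cT$, $\cT^0$ and $\cT-\cT^0$ follow, since $\int_0^t(t-s)^{-1/2}s^{-1/2}ds=\pi$.
\end{proof}

By \eqref{l1} and \eqref{l2}, for small $T$ the right sides of \eqref{eqw} and \eqref{eqp} are contractions on balls of radius $C(C_0)$ in $\bX$ and $\bX^+$. The second one is Lipschitz in $U$. This proves Proposition \ref{prop:fix}.

\subsection{Proof of Proposition \ref{prop:bd}}
\underline{The data.} Split $(1-\chi)\om=\zeta\om+\om_m$, where $\om_m$ is supported in $\{1\le y\le6\}$. We have $\lambda_n\le e^{T/(\nu t)}$, and $J$ is supported in $\{y\le2\}$. Since $T+4\theta\le c_1/2$, estimate \eqref{mid2} gives
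\begin{equation}\label{d1}
\|J\|_\bY+\|\chi_1\cU\om_m\|_\bV+\|U-U^\sharp\|_\bU\le Ce^{-c_1/(2\nu T_1)}.
\end{equation}
For $y\le3$, we have $\cU(\zeta\om)=\frac12\int_5^\infty(P_{z+y}+P_{z-y})\zeta\om\,dz$, and $z-y\ge2$ in this integral. Hence, for all $y>0$,
\begin{equation}\label{d2}
\|(\chi_1\cU(\zeta\om))_n\|_{L^1_x}\le Ce^{-2|n|},\qquad \|(\chi_1\cU(\zeta\om)-U^\sharp)_n\|_{L^1_x}\le Cy\jb ne^{-2|n|}.
\end{equation}
Finally,
\begin{equation}\label{Phi}
U_n^\sharp=\int\Phi_n(X')\om(X')\,dX',\qquad \Phi_n(X')=\zeta(y')\,P(\cdot-x',y')_n\in L^1(\R).
\end{equation}
The derivatives of $\Phi_n$ of order at most $3$ have $L^1$ norm at most $Ce^{-2|n|}$. Pairing with functions in $L^\infty(\R)$ and using \eqref{mid3}, we get $t^{1/2}\|\pa_tU^\sharp_n\|_1\le Ce^{-2|n|}$. Therefore
\[
\|U^\sharp\|_{\bU^+}+\|a\|_\bV+\|U\|_\bU+\|J\|_\bY\le C_0,
\]
with $C_0$ independent of $T$. Proposition \ref{prop:fix} provides a solution $\tilde w$ of \eqref{eqw} with $\|\tilde w\|_\bX\le C$.

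\underline{Identification.} We show that $w=\tilde w$. By \eqref{pt}, $\tilde w\in L^2_tL^2$, $\BS[\tilde w]\in L^\infty_tL^2$, and $\BS[\tilde w](t)\to0$ in $L^2$ as $t\to0$. The same is true of $w$. For mollified data this follows from the energy class and from $\chi\om_0=0$, since multiplication by $\chi$ is bounded on $\dot H_0^1(\R^2_+)$ by Hardy's inequality. For the limit solution it follows from $w\in\bX$.

Let $\bar w=w-\tilde w$ and $v=\BS[\bar w]=\nabla^\perp\psi$. Both $w$ and $\tilde w$ satisfy \eqref{pde}. Hence $v\in L^\infty_tL^2\cap L^2_tH_0^1$ and
\[
\pa_t\bar w-\nu\Delta\bar w+\dv(\tilde u\,\bar w+v\,w)=0,\qquad \tilde u=\BS[\tilde w]+\Big(a,-\int_0^y\pa_xa\Big)\in L^\infty_{t,X}.
\]
Thus $v$ is a weak solution of the Stokes system with a force in $L^2_{t,X}+L^{4/3}_{t,X}$. Since $v\in L^4_{t,X}$, the energy equality holds. As $v\cdot\nabla\psi=0$, it gives
\[
\frac12\frac d{dt}\|v\|_2^2+\nu\|\bar w\|_2^2\le\|\tilde u\|_\infty\|\bar w\|_2\|v\|_2.
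\]
By Gronwall's lemma, $v=0$. \qed

\subsection{Proof of Proposition \ref{prop:comp}}
Let $p=\om^P_\nu[U^\sharp]$, so that $\|p\|_{\bX^+}\le C$. Subtracting \eqref{eqp} from \eqref{eqw}, we have
\begin{align*}
w-p={}&-\cT(U-U^\sharp)-(\cT-\cT^0)U^\sharp+\cS J-(\cS-\cS^0)B(U^\sharp+\cU^0p,p)\\
&-\cS\big(B(a+\cU w,w)-B(a+\cU p,p)\big)-\cS B(\chi_1\cU\om_m,p)-\cS B(\bar a,p),
\end{align*}
where $\bar a=\chi_1\cU(\zeta\om)-U^\sharp+(\cU-\cU^0)p$.

By \eqref{d1} and Lemma \ref{lem:semi}, the first four terms and the sixth are $O(\sqrt{\nu T_1})$ in $\bX$. The fifth is at most $C\sqrt T\|w-p\|_\bX$, and is absorbed by the left side. For the last term, we have
\[
\|((\cU-\cU^0)p)_n(y)\|_{L^1_x}\le C\jb n\int(y+z)\|p_n(z)\|_{L^1_x}dz.
\]
Together with \eqref{d2}, this gives
\[
\sum_n\jb n\sup_{t,y}\lambda_n\frac{\|\bar a_n\|_{L^1_x}}{y+\sqrt{\nu t}}\le C.
\]
The same bound holds for $y^{-1}\int_0^y\bar a$. Repeat the proof of \eqref{l1}, using the exponent $2\theta$ of $p$ to absorb the factor $y+\sqrt{\nu t}$. We get $\|B(\bar a,p)\|_\bY\le C\sqrt{\nu T_1}$, which completes the proof. \qed

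\section{Estimates near the point vortices}\label{sec:pv}

In this section $\om_0=\sum_j\alpha_j\delta_{z_j}$, the viscosity is small, and constants may depend on $\om_0$. We write $\eps=\sqrt{\nu t}$ and $X_j(t)=\int X\rho_j\,dX$.

\subsection{The external field}
By \eqref{mid1}, \eqref{mom} and the Cauchy--Schwarz inequality, every moment of $\rho_j$ outside $B(z_j,1)$ is $O(\ee)$. In particular $|X_j-z_j|\le2$. Let $F_j=u-\alpha_jk*\rho_j$. Then $|F_j|\le C/\eps$ on $\R^2$, and $X_j'=\int F_j\rho_j$. Define
\[
\Psi_j(t,X)=\sum_{i\ne j}\alpha_i\Gamma(X,X_i)-\frac{\alpha_j}{2\pi}\log|X-X_j^*|+\int\Gamma(X,X')w(X')\,dX'.
\]
Let $\tilde\Psi_j$ be the same expression with each point mass $\delta_{X_i}$, $1\le i\le N$, replaced by $\rho_i\mathbf 1_{B(z_i,1)}$. Both functions are harmonic in $B(z_j,8)$, with bounded derivatives. By \eqref{bw}, $F_j=\nabla^\perp\tilde\Psi_j+O(\ee)$ in that ball.

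The self-induced velocity does not contribute to the evolution of $I_j=\int|X-X_j|^2\rho_j$. Hence
\[
I_j'=4\nu+2\int(X-X_j)\cdot\big(F_j-\nabla^\perp\tilde\Psi_j(X_j)\big)\rho_j\le4\nu+CI_j+O(\ee).
\]
Since $I_j(0^+)=0$, we get $I_j\le C\eps^2$. Taylor expansion at the centers of mass now gives
\begin{equation}\label{ext}
\|\tilde\Psi_j-\Psi_j\|_{C^4(B(z_j,8))}\le C\eps^2,\qquad X_j'=\nabla^\perp\Psi_j(X_j)+O(\eps^2).
\end{equation}
If $\varphi\in C^2_b(0\le y\le2)$ vanishes on the wall, then
\[
\frac d{dt}\int\varphi w=\int(u\cdot\nabla\varphi+\nu\Delta\varphi)w+\int\varphi J+\nu\int_{y=0}w\,\pa_y\varphi\,dx=O(t^{-1/2}),
\]
by \eqref{pt} and because $u$ is bounded for $y\le2$. Taking $\varphi=\nabla_X^m\Gamma(X,\cdot)$, we find $|\pa_t\nabla^m\Psi_j|\le Ct^{-1/2}$ on $B(z_j,8)$.

\subsection{The modified entropy}
\begin{proposition}\label{prop:ent}
Write $\rho_j=\eps^{-2}W(t,\eta)$, with $\eta=(X-X_j)/\eps$. Then
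\[
\cH(t):=\int W\log(W/G)\,d\eta\le C\eps^4,\qquad \|W-G\|_1\le C\eps^2.
\]
\end{proposition}

\begin{proof}
Put $\alpha=\alpha_j$, $W_R=W-G$ and $\cL=\Delta+\frac12\eta\cdot\nabla+1$. We have $\int\eta W=0$ and
\[
t\pa_tW+\Big(\frac\alpha\nu k*W+V\Big)\cdot\nabla W=\cL W,\qquad V=\frac t\eps\big(F_j(X_j+\eps\eta)-X_j'\big).
\]
Since $W\le C$ and $\int|\eta|^2W\le C$, we know a priori that $\cH\le C$. For $t>0$ the drift is bounded and all moments are finite, which justifies the identities below.

\underline{The strain.} Let $\varsigma$ be a radial cut-off, equal to $1$ on $B(0,3)$ and supported in $B(0,4)$. Put
\[
\hat\Psi(Y)=\tilde\Psi_j(X_j+Y)-\tilde\Psi_j(X_j)-Y\cdot\nabla\tilde\Psi_j(X_j),\qquad V^\flat(\eta)=\frac t\eps\big(\nabla^\perp(\varsigma\hat\Psi)\big)(\eps\eta).
\]
Then $V=V^\flat+V^0(t)+V^r$, where $V^0$ is a constant vector with $|V^0|\le Ct\eps$, and $\int\jb\eta^m|V^r|W=O(\ee)$ for every $m$. Let $Q_2,Q_3$ be the homogeneous Taylor polynomials of $\Psi_j$ at $X_j$, of degrees $2$ and $3$. By \eqref{ext}, on all of $\R^2$,
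\begin{equation}\label{Vb}
\dv V^\flat=0,\qquad |V^\flat|\le Ct|\eta|,\qquad V^\flat=t\nabla^\perp(Q_2+\eps Q_3)+O(t\eps^2\jb\eta^3).
\end{equation}

\underline{The corrector.} The polynomial $\eta\cdot\nabla^\perp Q_l=-\pa_\vartheta Q_l$ is harmonic. By Lemma \ref{lem:A}, we can solve $\alpha\cA h_l=\frac12\eta\cdot\nabla^\perp Q_l$ for $l=2,3$. For a small $\delta$, and $\nu$ so small that $\eps\le\delta$, let
\[
h=\eps^2\varsigma_\delta\,(h_2+\eps h_3),\qquad \varsigma_\delta(\eta)=\varsigma(\eps\eta/\delta).
\]
The coefficients of $Q_l$ and of $t\pa_tQ_l$ are bounded. So, with $C$ independent of $\delta$,
\begin{equation}\label{hb}
|t\pa_th|+\sum_{m\le2}\jb\eta^m|\nabla^mh|\le C\eps^2\jb\eta^4\mathbf 1_{|\eta|\le4\delta/\eps}\le C\delta^2\jb\eta^2.
\end{equation}
The functions $h$ and $\bar h:=t\pa_th+\Delta h-\frac12\eta\cdot\nabla h$ contain only the angular modes $2$ and $3$. They are therefore orthogonal to $G$ and $\eta G$. By \eqref{hb} and Lemma \ref{lem:ent}, we can fix $\delta$ so that
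\begin{equation}\label{small}
\int(|h|+|\bar h|)|W_R|\le\tfrac18\cH+C\eps^4.
\end{equation}
Call $\varphi$ \emph{admissible} if $|\varphi|\le Ct\min(\eps^2\jb\eta^4,\jb\eta^2)$. Lemma \ref{lem:ent} with $\lambda=Ct$ gives
\begin{equation}\label{adm}
\int|\varphi||W_R|\le Ct(\cH+\eps^4)\qquad\text{for admissible }\varphi.
\end{equation}
By \eqref{Vb} and \eqref{hb}, $(V^\flat+V^0)\cdot\nabla h$ is admissible. We claim that so is
\[
\mathcal R:=\tfrac12\eta\cdot V^\flat-\tfrac\alpha\nu\cA h.
\]
Indeed,
\[
\cA(\varsigma_\delta h_l)-\varsigma_\delta\cA h_l=\tfrac12\Delta^{-1}\big((\varsigma_\delta-1)G\pa_\vartheta h_l\big)+\tfrac12(1-\varsigma_\delta)\Delta^{-1}(G\pa_\vartheta h_l)=O(\eps^2)
\]
uniformly in $\eta$. Hence $\mathcal R=\frac12\eta\cdot(V^\flat-t\varsigma_\delta\nabla^\perp(Q_2+\eps Q_3))+O(t\eps^2)$, which is $O(t\jb\eta^2)$. The other bound follows from \eqref{Vb} where $\varsigma_\delta=1$, and from $\eps|\eta|\ge\delta$ elsewhere.

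\underline{The entropy identity.} Let $\mathcal I=\int W|\nabla\log(W/G)|^2$. The logarithmic Sobolev inequality \cite{Gr} states that $\mathcal I\ge\cH$. The velocity is divergence free, and $\int W\eta\cdot(k*W)=\int G\eta\cdot V^\flat=\int\eta W=0$. Therefore
\[
t\cH'=-\mathcal I+\tfrac12\int\eta\cdot V^\flat\,W_R+O(\ee).
\]
Next, $(k*G)\cdot\nabla h=\Theta\pa_\vartheta h$ and $\int G(k*W_R)\cdot\nabla h=\frac12\int W_R\Delta^{-1}(G\pa_\vartheta h)$. Therefore
\[
t\frac d{dt}\int hW=\int\bar hW_R+\frac\alpha\nu\int W_R\,\cA h+\frac\alpha\nu\int W_R(k*W_R)\cdot\nabla h+\int WV\cdot\nabla h.
\]
The functional $\cF=\cH-\int hW=\cH-\int hW_R$ thus satisfies
\begin{equation}\label{F}
\begin{aligned}
t\cF'={}&-\mathcal I+\int\big(\mathcal R-\bar h-(V^\flat+V^0)\cdot\nabla h\big)W_R\\
&-\int GV^\flat\cdot\nabla h-\frac\alpha\nu\int W_R(k*W_R)\cdot\nabla h+O(\ee).
\end{aligned}
\end{equation}
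The first integral is controlled by \eqref{small} and \eqref{adm}. For the second, $\int Gh\cA h=0$ gives
\[
\int GV^\flat\cdot\nabla h=\tfrac12\int Gh\,\eta\cdot V^\flat=\int Gh\,\mathcal R=O(t\eps^4).
\]
For the third, we symmetrize and use $|\nabla^2h|\le C\eps^2\jb\eta^2$. By \eqref{pin}, this term is at most
\[
Ct\int\jb\eta^2|W_R|\int|W_R|\le Ct(\cH+\sqrt\cH)\min(1,\sqrt\cH)\le Ct\cH.
\]
So $t\cF'\le-\frac78\cH+Ct\cH+C\eps^4$.

By \eqref{small}, we can choose $C_1$ so that $\tilde\cF=\cF+C_1\eps^4$ satisfies $\frac78\cH\le\tilde\cF\le\frac98\cH+C\eps^4$. Then
\[
t\tilde\cF'\le-\tfrac12\tilde\cF+Ct\tilde\cF+C\nu^2t^2.
\]
As $\tilde\cF$ is bounded, $t^{1/2}\tilde\cF\to0$ when $t\to0$. Integrating $(t^{1/2}e^{-Ct}\tilde\cF)'\le C\nu^2t^{3/2}$ gives $\tilde\cF\le C\eps^4$. The $L^1$ bound follows from \eqref{pin}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Estimate \eqref{main4} follows from Proposition \ref{prop:ent}, \eqref{pt} and \eqref{bw}.

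\underline{The slip velocity.} For $T$ small, depending only on $d$ and $M$, we have $|Z_j-z_j|\le1$ and $\|U^E\|_{\bU^+}\le C_0$. For $X\in B(z_j,8)$ and $y'\le2$,
\begin{equation}\label{Gam}
\Gamma(X,X')=-y'P(x-x',y)+O(y'^2),
\end{equation}
and this expansion may be differentiated in $X$. By \eqref{ext} and \eqref{pt}, $X_j'=\cK_j(X_1,\dots,X_N)+O(\eps)$. Hence $|X_j-Z_j|+|X_j'-Z_j'|\le C\sqrt\nu$.

Let $\|\varphi\|_{C^3}\le1$, with $\varphi$ supported in $\{y\ge5\}$. Then
\[
\frac d{dt}\int\varphi\rho_j=\nu\int\Delta\varphi\,\rho_j+\int F_j\cdot\nabla\varphi\,\rho_j+\frac{\alpha_j}2\iint k(X-X')\cdot\big(\nabla\varphi(X)-\nabla\varphi(X')\big)\rho_j\rho_j.
\]
The second term equals $X_j'\cdot\nabla\varphi(X_j)+O(\eps)$. Up to $O(\eps)$, the double integral equals
\[
\iint k(\eta-\eta')\cdot\nabla^2\varphi(X_j)(\eta-\eta')\,W(\eta)W(\eta').
\]
This kernel is bounded and has zero angular mean. So the integral vanishes for $W=G$, and it is $O(\eps^2)$ by Proposition \ref{prop:ent}. The contribution of $b$ to $\frac d{dt}\int\varphi\om$ is $O(\ee)$. Thus
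\[
\frac d{dt}\Big(\int\varphi\om-\sum_j\alpha_j\varphi(Z_j)\Big)=O(\sqrt\nu).
\]
By \eqref{Phi} and $U^\sharp(0)=U^E(0)$, we get $\|U^\sharp-U^E\|_{\bU^+}\le C\sqrt{\nu T_1}$. Propositions \ref{prop:fix} and \ref{prop:comp} then give
\[
\|w-\om^P_\nu[U^E]\|_\bX\le C\sqrt{\nu T_1}.
\]
This proves \eqref{main1} and \eqref{main2} with $U^E$.

\underline{The trajectories.} The last estimate, with $T_1=t$, gives $\int yw\,dy=\sqrt\nu D+O(\nu t)$ in $L^1(\R)$. Also $\|D\|_1\le C\sqrt t$, so $Z^1=O(t^{3/2})$. By \eqref{ext} and \eqref{Gam},
\[
X_j'=\cK_j(X_1,\dots,X_N)-\sqrt\nu\,\nabla^\perp(P_yD)(X_j)+O(\nu t).
\]
By \eqref{Z1}, the curves $Z_j+\sqrt\nu Z_j^1$ satisfy the same system with an error $O(\nu t^2)$. Gronwall's lemma gives \eqref{main5}.

\underline{Identification for $N=1$.} By \cite[Theorem 1.4]{DG}, there is only one mild solution in $C((0,T);L^1\cap L^{4/3})$ satisfying the no-slip condition, with $\om(t)\rightharpoonup\alpha\delta_{z_1}$, such that $\|\om\|_1$ and
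\[
t^{1/8}\big\|\om-\alpha\eps^{-2}G((\cdot-z_1)/\eps)\big\|_{4/3}
\]
stay bounded as $t\to0$. Our solution is mild and continuous, by \eqref{crude} and by \eqref{duh} started at positive times. For fixed $\nu$, \eqref{pt} gives $\|w\|_{4/3}=O(t^{-1/8})$. Since $|X_1-z_1|\le Ct$, the function $\rho_1-\eps^{-2}G((\cdot-z_1)/\eps)$ is $O(t^{1/2})$ in $L^1$ and $O(t^{-1})$ in $L^\infty$. It is therefore bounded in $L^{4/3}$, and the two solutions coincide.

\underline{The rebound.} We compute the first two terms of the small-time expansion of $D$, which goes back to Blasius \cite{Bl}. Take $\nu=1$ in \eqref{eqp}, with
\[
U=U^E=\alpha P\Big(x-\frac{\alpha t}{4\pi y_0},y_0\Big).
\]
Let $U_0=U(0)$ and $p_0=-2g_tU_0$. Since $\pa_tU$ is bounded, the last bound in \eqref{l3} and the bounds on $H^0$ give $\|p-p_0\|_\bX\le CT_1$. By \eqref{l1}, $B(U+\cU^0p,p)=B_0+O(T_1)$ in $\bY$, where $B_0=B(U_0+\cU^0p_0,p_0)$. As $U_0+\cU^0p_0=U_0\erf(y/2\sqrt t)$, we find
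\[
B_0=U_0U_0'\,\pa_y\Big[\varrho\Big(\frac y{2\sqrt t}\Big)\Big],\qquad \varrho(s)=1-\erf^2s+\erf's\int_0^s\erf\ \ge\ \erfc s.
\]
Take the first moment in $y$ of \eqref{eqp}, using
\[
\int_0^\infty yH^0\,dy=2\sqrt{\tau/\pi},\qquad \int_0^\infty yS^0\,dy=\int_0^z\erf\Big(\frac{z'}{2\sqrt\tau}\Big)dz'\le z.
\]
We obtain, in $L^1(\R)$,
\begin{equation}\label{D}
D=-2\sqrt{t/\pi}\,U+t^{3/2}\Big(\frac2{3\sqrt\pi}\pa_tU+\kappa\,U\pa_xU\Big)+O(t^{5/2}),
\end{equation}
where
\[
\kappa=\int_0^1\!\!\int_0^\infty\erf\Big(\frac z{2\sqrt{1-s}}\Big)\varrho\Big(\frac z{2\sqrt s}\Big)dz\,ds\ \ge\ \frac2{\sqrt\pi}\int_0^1(1-\sqrt{1-s})\,ds=\frac2{3\sqrt\pi}.
\]
For the lower bound we replaced $\varrho$ by $\erfc$, and used
\[
\int_0^\infty\erfc\Big(\frac z{2\sqrt s}\Big)\erfc\Big(\frac z{2\sqrt{s'}}\Big)dz=\frac2{\sqrt\pi}\big(\sqrt s+\sqrt{s'}-\sqrt{s+s'}\big).
\]

Write $Z^1=(\xi_1,\xi_2)$. For one vortex, $\cK=(\alpha/(4\pi y),0)$, so \eqref{Z1} reads
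\[
\xi_1'=-\frac{\alpha\,\xi_2}{4\pi y_0^2}+\pa_y(P_yD)(Z),\qquad \xi_2'=\frac1\alpha\int_\R D\,\pa_xU\,dx.
\]
We have $\pa_tU=-\frac\alpha{4\pi y_0}\pa_xU$ and
\[
\int U\pa_xU=0,\qquad \int(\pa_xU)^2=\frac{\alpha^2}{4\pi y_0^3},\qquad \int U(\pa_xU)^2=\frac{5\alpha^3}{32\pi^2y_0^4}.
\]
Hence \eqref{D} gives
\[
\xi_2'=\frac{\alpha^2t^{3/2}}{\pi^2y_0^4}\Big(\frac{5\kappa}{32}-\frac1{24\sqrt\pi}\Big)+O(t^{5/2}),
\]
and the bracket is at least $1/(16\sqrt\pi)$. Finally, $\pa_y(P_yU)(Z)=-\alpha/(4\pi y_0^2)$, so that
\[
\xi_1'=\frac{\alpha\sqrt t}{2\pi^{3/2}y_0^2}+O(t^{3/2}).
\]
Integrating in time proves \eqref{main6}. \qed

\appendix
\section{Some technical lemmas}

\begin{lemma}\label{lem:mult}
Let $v\in L^1(\R)$, $0<\tau\le1$ and $r\ge0$. With $\|\cdot\|$ the $L^1$ norm,
\begin{gather*}
\|v_n\|_\infty\le C\|v_n\|\le C_m\jb n^{-m}\|v\|_{W^{m,1}},\qquad \|\pa_xv_n\|+\||D|v_n\|\le C\jb n\|v_n\|,\\
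\|P_2v_n\|\le Ce^{-2|n|}\|v_n\|,\qquad \|e^{\tau\pa_x^2}v_n\|+\sqrt\tau\,\||D|e^{\tau\pa_x^2}v_n\|\le Ce^{-c\tau n^2}\|v_n\|,\\
\|(P_r-1)v_n\|\le Cr\jb n\|v_n\|,\qquad \|(e^{\tau\pa_x^2}-1)v_n\|\le C\tau\jb n^2\|v_n\|.
\end{gather*}
\end{lemma}

\begin{proof}
The first inequality is Bernstein's. A Fourier multiplier has norm on $L^1$ at most $C$ times the $H^1(\R)$ norm of its symbol. Apply this after multiplying the symbol by $\tilde\phi(\cdot-n)$, where $\tilde\phi\in C_c^\infty(-\frac32,\frac32)$ equals $1$ on $[-1,1]$. By scaling, $|D|e^{\tau\pa_x^2/2}$ has norm $C\tau^{-1/2}$ on $L^1$. This proves the first two lines. The third follows by differentiating the contraction semigroups $P_r$ and $e^{\tau\pa_x^2}$.
\end{proof}

The next lemma is a form of the weighted Pinsker inequality of \cite{BV}.

\begin{lemma}\label{lem:ent}
Let $W$ be a probability density on $\R^2$ and $\cH=\int W\log(W/G)$. If $\lambda>0$ and $|\varphi|\le\lambda\jb\eta^2/8$, then
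\[
\int|\varphi||W-G|\le\lambda\cH+\frac C\lambda\int\varphi^2e^{-|\eta|^2/8}.
\]
Moreover,
\begin{equation}\label{pin}
\int|W-G|\le\min(2,\sqrt{2\cH}),\qquad \int\jb\eta^2|W-G|\le C(\cH+\sqrt\cH).
\end{equation}
\end{lemma}

\begin{proof}
Write $W=G(1+v)$. Then $\cH=\int G\,\Xi(v)$, where $\Xi(v)=(1+v)\log(1+v)-v$. We have $\Xi(|v|)\le\Xi(v)$ for $v\ge-1$. So Young's inequality gives, for $s\ge0$,
\[
s|v|\le\Xi(v)+e^s-1-s\le\Xi(v)+\tfrac12s^2e^s.
\]
Take $s=|\varphi|/\lambda$ and integrate against $\lambda G$. The first bound in \eqref{pin} is Pinsker's inequality. The second follows by taking $\varphi=\jb\eta^2$ and $\lambda=8+\cH^{-1/2}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abe} K. Abe, \emph{The vorticity equations in a half plane with measures as initial data}, Ann. Inst. H. Poincar\'e C 38 (2021).
\bibitem{Bl} H. Blasius, \emph{Grenzschichten in Fl\"ussigkeiten mit kleiner Reibung}, Z. Math. Phys. 56 (1908).
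\bibitem{BV} F. Bolley and C. Villani, \emph{Weighted Csisz\'ar--Kullback--Pinsker inequalities and applications to transportation inequalities}, Ann. Fac. Sci. Toulouse 14 (2005).
\bibitem{CFW} D. Cao, J. Fan and G. Wang, \emph{An improved bound on the support diameter of nonnegative planar Euler vorticity}, arXiv:2609.16869.
\bibitem{CL} E. Carlen and M. Loss, \emph{Optimal smoothing and decay estimates for viscously damped conservation laws, with applications to the 2-D Navier--Stokes equation}, Duke Math. J. 81 (1995).
\bibitem{DG} A.-L. Dalibard and T. Gallay, \emph{Viscous evolution of a point vortex in a half-plane}, arXiv:2603.21796.
\bibitem{De} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991).
\bibitem{DoG} M. Donati and T. Gallay, \emph{Fast relaxation of a viscous vortex in an external flow}, preprint.
\bibitem{Ga} T. Gallay, \emph{Interaction of vortices in weakly viscous planar flows}, Arch. Ration. Mech. Anal. 200 (2011).
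\bibitem{GW} T. Gallay and C. E. Wayne, \emph{Global stability of vortex solutions of the two-dimensional Navier--Stokes equation}, Comm. Math. Phys. 255 (2005).
\bibitem{Gr} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975).
\bibitem{HWYZ} J. Huang, C. Wang, J. Yue and Z. Zhang, \emph{The interaction between rough vortex patch and boundary layer}, arXiv:2412.03198.
\bibitem{ISG} D. Iftimie, T. Sideris and P. Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations 24 (1999).
\bibitem{Ka} T. Kato, \emph{Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary}, Seminar on Nonlinear Partial Differential Equations, Springer, 1984.
\bibitem{KVW} I. Kukavica, V. Vicol and F. Wang, \emph{The inviscid limit for the Navier--Stokes equations with data analytic only near the boundary}, Arch. Ration. Mech. Anal. 237 (2020).
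\bibitem{Mae} Y. Maekawa, \emph{On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{Maj} A. Majda, \emph{Remarks on weak solutions for vortex sheets with a distinguished sign}, Indiana Univ. Math. J. 42 (1993).
\bibitem{NN} Toan T. Nguyen and Trinh T. Nguyen, \emph{The inviscid limit of Navier--Stokes equations for analytic data on the half-space}, Arch. Ration. Mech. Anal. 230 (2018).
\bibitem{Ng} Trinh T. Nguyen, \emph{Global-in-time inviscid limit of the Navier--Stokes equations for vortex-wave data}, arXiv:2609.32233.
\bibitem{Or} P. Orlandi, \emph{Vortex dipole rebound from a wall}, Phys. Fluids A 2 (1990).
\bibitem{SC} M. Sammartino and R. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space I, II}, Comm. Math. Phys. 192 (1998).
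\bibitem{Sc} S. Schochet, \emph{The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation}, Comm. Partial Differential Equations 20 (1995).
\bibitem{Su} F. Sueur, \emph{A Kato type criterion for the zero viscosity limit of the incompressible Navier--Stokes flows with vortex sheets data}, arXiv:1708.08866.
\bibitem{WYZ1} C. Wang, J. Yue and Z. Zhang, \emph{The Navier--Stokes equations in $\R^2_+$ with point vortex initial data: construction of the solution}, arXiv:2604.05765.
\bibitem{WYZ2} C. Wang, J. Yue and Z. Zhang, \emph{The Navier--Stokes equations in $\R^2_+$ with point vortex initial data: Zero-viscosity limit}, arXiv:2604.05787.
\end{thebibliography}
\end{document}
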